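# Soliton resolution along a sequence of times for wave maps without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution along a sequence of times for classical wave maps from $\mathbb R^{1+2}$ into spheres, and more generally into compact homogeneous spaces. There is no assumption of symmetry or size, the error vanishes in the energy norm, and both blow-up and global solutions are covered. The main step holds for every compact target: apart from free radiation, no energy concentrates on the light cone.

## 1. Introduction

Let $M\subset\mathbb R^d$ be a compact Riemannian manifold without boundary, isometrically embedded. A map $\phi(t,x)\in M$, $x\in\mathbb R^2$, is a *wave map* if $\Box\phi\perp T_\phi M$, where $\Box=\partial^\alpha\partial_\alpha=-\partial_t^2+\Delta$. It is *classical* if it is smooth and constant for large $|x|$. Write
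$$\partial=(\partial_t,\nabla),\qquad e[\phi]=\tfrac12|\partial\phi|^2,\qquad \hat x=x/|x|.$$
The *solitons* are the maps
$$H_\ell(t,x)=H\big((I-\ell\otimes\ell)^{-1/2}(x-t\ell)\big),\qquad |\ell|<1,$$
where $H:\mathbb R^2\to M$ is a nonconstant harmonic map of finite energy.

After a change of coordinates, one end of a maximal classical solution takes one of two forms.

* **Blow-up case.** $\phi$ is classical on $(0,1]\times\mathbb R^2$ and does not extend smoothly to $t=0$. There are then a finite nonempty singular set $\Sigma$ and a regular part $V_*\in L^2$ with
$$\|\partial\phi(t)-V_*\|_{L^2(\operatorname{dist}(x,\Sigma)>t)}\to0\quad\text{as }t\to0.\tag{1.1}$$
* **Global case.** $\phi$ is classical on $[t_0,\infty)\times\mathbb R^2$ and constant for $|x|\ge t-1$.

### Previous results

For equivariant maps into $S^2$, resolution along a sequence of times is due to Côte [C] and Jia–Kenig [JK]. Resolution for all times is due to Duyckaerts–Kenig–Martel–Merle [DKMM] and Jendrej–Lawrie [JL].

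Without symmetry, the best results known to me are the following.

* Sterbenz and Tataru [ST1, ST2] showed that a solution which blows up or fails to scatter concentrates at least one soliton.
* For spheres, Grinis [Gr] obtained a decomposition into solitons strictly inside the light cone, along a sequence of times. His decomposition has an extra term on the boundary of the cone, whose energy is not controlled.
* Duyckaerts, Jia, Kenig and Merle [DJKM2] removed that term for blow-up solutions into $S^2$ of energy below $4\pi+\epsilon$, with $\epsilon$ small. In that range they obtained the decomposition for all times. They state the exclusion of energy near the cone in general as an open question, and also leave open the global case.

### New results

**Theorem A.** *Let $M$ be any compact target.*

*(i) In the blow-up case, for each $z\in\Sigma$,*
$$\lim_{\delta\to0}\limsup_{t\to0}\int_{(1-\delta)t<|x-z|<t}e[\phi](t)\,dx=0.$$

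*(ii) In the global case there is a finite-energy solution $w:\mathbb R^{1+2}\to\mathbb R^d$ of $\Box w=0$ with*
$$\lim_{\delta\to0}\limsup_{t\to\infty}\|\partial(\phi-w)(t)\|_{L^2(|x|>(1-\delta)t)}=0.$$

A set $\mathcal T$ of times has *logarithmic density one* if $\{|\log t|:t\in\mathcal T\}$ has density one at infinity.

**Theorem B.** *Suppose the isometry group of $M$ acts transitively, for example $M=S^n$. There is a set $\mathcal T$ of logarithmic density one with the following property. Every sequence $t_n\in\mathcal T$ tending to $0$ (blow-up case) or $\infty$ (global case) has a subsequence along which*
$$\partial\phi(t_n,x)=R_n(x)+\sum_{j=1}^{m}\frac1{\lambda_n^j}(\partial H^j_{\ell_j})\Big(0,\frac{x-x_n^j}{\lambda_n^j}\Big)+o_{L^2(\mathbb R^2)}(1).\tag{1.2}$$
*Here the $H^j_{\ell_j}$ are finitely many solitons, and*
$$\frac{\lambda_n^j}{t_n}\to0,\qquad\frac{x_n^j-z_j}{t_n}\to\ell_j,\qquad \frac{\lambda^i_n}{\lambda^j_n}+\frac{\lambda^j_n}{\lambda^i_n}+\frac{|x^i_n-x^j_n|}{\lambda^j_n}\to\infty\quad(i\ne j).$$
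*In the blow-up case $R_n=V_*$ and $\{z_1,\dots,z_m\}=\Sigma$. In the global case $R_n=\partial w(t_n)$ and $z_j=0$.*

**Corollary C.** *Let $M=S^2$ and $z\in\Sigma$. Suppose that, in one decomposition (1.2), the solitons at $z$ have a common velocity $\ell$ and degrees of the same sign. Then every sequence $t_n\to0$ has a subsequence along which (1.2) holds on $B(z,t_n)$, with all velocities equal to $\ell$. The hypothesis holds, with exactly one soliton, whenever $\lim_{t\to0}\int_{B(z,t)}e[\phi]<8\pi$.*

We do not prove (1.2) for all times in general. For non-homogeneous targets we prove only Theorem A.

### Method

We follow the scheme of Jia [J] for the focusing semilinear equation, developed further in [DJKM1]. There, a Morawetz estimate and a virial identity confine the non-solitonic energy to a thin outgoing shell. Profiles in the shell are then transported to a fixed regular time, where concentration is impossible.

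For wave maps such transport is available only at small energy. We apply it to one short arc of the shell at a time, using finite speed of propagation. An arc of mass $a$ produces an error $O(a^{3/2})$, so the total error disappears under subdivision. Point masses cannot be subdivided, but a Lorentz boost makes them small. Thus we need no large-data perturbation theory. The role of the virial identity is played by Lemma 6.2.

## 2. Preliminaries

Put $p=-\partial_t\phi\cdot\nabla\phi$ and $\bar\partial\phi=\nabla\phi+\hat x\,\partial_t\phi$. Then $\partial_te+\operatorname{div}p=0$, and $\partial_tp$ is the divergence of a tensor bounded by $Ce$. The energy flux density through a cone $|x|=t-c$ is $e-\hat x\cdot p=\frac12|\bar\partial\phi|^2$. For a solution of energy $E$ this gives
$$\int\!\!\int_{|x|=t-c}|\bar\partial\phi|^2\,d\sigma\,dt\le2E.\tag{2.1}$$
Classical data of small energy give global classical solutions [T1, Ta].

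**Lemma 2.1.** *Let $K=\{r\theta:0\le r\le h(\theta)\}$ with $\|h-1\|_{C^1(S^1)}\le\frac12$. Let $\Omega$ be $K$ or the closure of its complement. If classical data have energy less than $\epsilon^2\ll1$ in $\Omega$, they agree on $\Omega$ with classical data of total energy at most $C(M)\epsilon^2$.*

*Proof.* A radial bi-Lipschitz map reduces the construction to a disc. Enlarge $\Omega$ slightly, keeping its energy below $\epsilon^2$. Choose a concentric circle in $\Omega$, of comparable radius, on which $\int|\partial_\theta\phi|^2d\theta\lesssim\epsilon^2$. Reflect the annulus between this circle and $\partial\Omega$ across $\partial\Omega$.

The new boundary loop has diameter $O(\epsilon)$. Linear interpolation in a chart joins it to a constant with energy $O(\epsilon^2)$. Mollify away from the original $\Omega$ and project to $M$. Cut off the velocity inside the added collar. ∎

We recall why (1.1) holds. The monotone limit $E_z=\lim_{t\to0}\int_{B(z,t)}e$ exists. If it is below a small constant, Lemma 2.1 and finite speed of propagation show that $\phi$ extends smoothly to $t=0$ near $z$. The remaining points form the finite set $\Sigma$, and $V_*=\partial\phi(0)$ off $\Sigma$. For $z=0$ and $t<\min(\tau,\rho)$, the energy inequality gives
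$$\int_{t<|x|<\rho}e(t)\le\int_{\tau<|x|<\tau+\rho}e(\tau)+\frac12\int_0^\tau\!\!\int_{|x|=t'}|\bar\partial\phi|^2\,d\sigma\,dt'.\tag{2.2}$$
Taking first $\tau$ and then $\rho$ small proves (1.1).

The next lemma is also in [ST2, §6].

**Lemma 2.2.** *Let $\phi$ be a smooth wave map near $\{|x|\le t,\ 0<t\le t_0\}$, and let $\kappa>0$. For some $\tau>0$ there is a classical wave map on $(0,\tau]\times\mathbb R^2$ which equals $\phi$ in the cone and has energy at most $\kappa$ in $|x|>t$ at every time.*

*Proof.* We may assume $\kappa$ is small. The flux through the cone is finite. Hence we can choose $\tau$ so that the flux over $(0,\tau]$ and $\int|\partial_\theta\phi|^2d\theta$ on $\{|x|=t=\tau\}$ are both much smaller than $\kappa$. Extend the data outward by the interpolation used above, and solve backward.

The exterior energy increases only by the flux, so it stays below $\kappa$. Since $\phi$ is smooth in the closed cone, no singular point can occur at a positive time. ∎

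For $G\in L^2(\mathbb R\times S^1;\mathbb R^d)$ put
$$\mathcal R_G(t,x)=|x|^{-1/2}G(|x|-t,\hat x)\,(-1,\hat x).$$
We use the radiation field theorem [F, CL]. Every finite-energy free wave $w$ has a unique $G$ with $\|\partial w(t)-\mathcal R_G(t)\|_2\to0$ as $t\to\infty$. The energy of $w$ is $\|G\|_2^2$, and every $G$ occurs.

## 3. Small wave maps

Let $P_k$ be the spatial Littlewood–Paley projections and $f_k=P_kf$. The low-frequency part $f_{<k}$ includes the constant at infinity. Let $q_k=q(2^{-k}D)$ have smooth real radial symbols supported in $2^{k-1}\le|\xi|\le2^{k+1}$, with $\sum q_k^2=1$.

**Proposition 3.1.** *Let $\psi$ be a classical wave map of energy at most $\epsilon^2\ll1$. There are matrix functions $U_k(t,x)$ such that the following hold, with constants depending only on $M$.*

*(a) $|U_k^TU_k-I|\lesssim\epsilon^2$ and $|\nabla U_k|\lesssim\sum_{j\le k}(2^j|\psi_j|+|\nabla\psi_j|)$.*

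*(b) For any free waves $z_k$, the function $t\mapsto\sum_k\langle U_kq_k\partial\psi(t),\partial z_k(t)\rangle_{L^2}$ has oscillation at most $C\epsilon^2(\sum_k\|\partial z_k\|_2^2)^{1/2}$.*

*(c) There is a finite-energy free wave $w$ with $\|\partial(\psi-w)(t)\|_2\to0$ as $t\to\infty$.*

This rests on Tao's renormalization [T1], in Tataru's form for general targets [Ta]. We derive the version we need from published estimates.

### Quoted estimates

Let $Q(f,g)=\partial^\alpha f\,\partial_\alpha g$. On each time interval there are translation-invariant norms $S$ and $N$, with $\|f\|_S\approx\|f\|_\infty+(\sum\|f_k\|_S^2)^{1/2}$. For some $\delta>0$ they satisfy the following, uniformly in the interval:
$$\|\partial f_k\|_{L^\infty L^2}\lesssim\|f_k\|_S\lesssim\|\partial f_k(t_0)\|_2+\|\Box f_k\|_N,\tag{3.1}$$
$$\|P_k(fg_b)\|_Y\lesssim2^{-\delta(b-k)_+}\|f\|_S\|g_b\|_Y\qquad(Y=S\text{ or }N),\tag{3.2}$$
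$$\|P_kQ(f_b,g_l)\|_N\lesssim2^{-\delta(\max(b,l)-k)}\|f_b\|_S\|g_l\|_S,\tag{3.3}$$
$$\|P_k(h_aQ(f_b,g_l))\|_N\lesssim2^{-\delta(\max(a,b,l)-k)}\,2^{-\delta(a-\min(b,l))_+}\|h_a\|_S\|f_b\|_S\|g_l\|_S.\tag{3.4}$$
See [T1], [ST1, Proposition 2.3] and the summary in [DJKM2, §2]. For consecutive subintervals $I_i$ of $I$ one also has [ST1, §5]
$$\sum_i\|f_k\|_{N[I_i]}^2\lesssim\|f_k\|^2_{N[I]}.\tag{3.5}$$

Fix $0<\delta_0\ll\delta$ and put $c_k=\sum_j2^{-\delta_0|j-k|}\|P_j\partial\psi(1)\|_2$. Then $\sum c_k^2\lesssim\epsilon^2$, and $\sum c_k<\infty$ because the data are classical. The small-energy theorem with frequency envelopes and the Moser estimate ([Ta]; [ST1, Theorem 4.1 and Proposition 2.3]) give
$$\|P_kF(\psi)\|_S\lesssim_Fc_k\quad\text{for every smooth }F.\tag{3.6}$$

A multiplier with integrable kernel is an average of translations. It may therefore be discarded when applying these estimates.

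### Proof of Proposition 3.1

Fix $k$, put $k_*=k-100$, and write $\equiv$ for equality up to $O(\epsilon c_k)$ in $N$.

**Step 1: the paradifferential equation.** Let $F=F(\psi)$, and let $f,g$ be components of $\psi$. We claim
$$q_k(FQ(f,g))\equiv\sum_{b\le k_*}F_{<b-10}\big(Q(f_b,q_kg)+Q(g_b,q_kf)\big),\tag{3.7}$$
$$\sum_{b\le k_*}\partial^\alpha f_b\,q_k(F\partial_\alpha g)\equiv\sum_{b\le k_*}F_{<b-10}Q(f_b,q_kg).\tag{3.8}$$
Decompose into pieces $f_b,g_l$. In (3.7) it suffices by symmetry to treat $b\le l$. Split $F=F_{<b-10}+\sum_{a\ge b-10}F_a$.

By (3.4), the terms containing $F_a$ contribute at most
$$\sum_{\substack{a\ge b-10\\ \max(a,b,l)\ge k-O(1)}}2^{-\delta(\max(a,b,l)-k)}2^{-\delta(a-\min(b,l))_+}c_ac_bc_l\lesssim\epsilon^2c_k.$$
Indeed, for $l\ge a$ the sum over $b$ gives a factor $c_a$, and $\sum c_a^2\lesssim\epsilon^2$. For $l<a$ the sum over $b,l$ gives a factor $c_a^2$.

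The terms containing $F_{<b-10}$ with $b>k_*$ occur only in (3.7). By (3.2) and (3.3) they contribute $\sum_{k_*<b\le l}2^{-\delta(l-k)/2}c_bc_l\lesssim c_k^2$.

In the remaining terms $l=k+O(1)$, and we commute $q_k$ past factors of frequency $O(2^b)$. A commutator $[q_k,h]v$ is $2^{-k}$ times a bounded average of products of translates of $\nabla h$ and $v$. The error is therefore at most $C\sum_{b\le k_*}2^{b-k}c_bc_k\lesssim c_k^2$. This proves the claim.

The equation reads $\Box\psi=-\Gamma(\psi)(\partial^\alpha\psi,\partial_\alpha\psi)$, where $\Gamma$ is a symmetric normal-valued bilinear form on $\mathbb R^d$. Define matrices by $\Gamma_rv=\Gamma(e_r,v)$. Then $\Gamma_r(\psi)^T\partial_\alpha\psi=0$. Apply (3.7) to $\Gamma_r$ and (3.8) to $\Gamma_r^T$. With the antisymmetric matrices $A_r=(\Gamma_r-\Gamma_r^T)(\psi)$, and summing over $r$, we get
$$\Box q_k\psi\equiv-2\sum_{j_0<j\le k_*}A_{r,<j-10}\,Q(\psi^r_j,q_k\psi).\tag{3.9}$$
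Here $j_0$ is chosen with $\sum_{j\le j_0}c_j\le\epsilon$, so the terms $j\le j_0$ are negligible by (3.2) and (3.3).

**Step 2: the gauge.** Define
$$B_j=A_{r,<j-10}\psi^r_j,\qquad V_{i,j}=(I+B_{i+1})\cdots(I+B_j),\qquad U=U_k=V_{j_0,k_*},$$
with empty products equal to $I$. The matrix $V_{i,j}$ has frequency at most $2^{j+3}$. Since $(I+B_j)^T(I+B_j)=I+O(c_j^2)$, part (a) follows.

We have $V_{i,l}=I+\sum_{i<j\le l}V_{i,j-1}B_j$, and (3.2) gives
$$\|P_a(V_{i,j-1}B_j)\|_S\lesssim2^{-\delta|j-a|}c_j\|V_{i,j-1}\|_S.\tag{3.10}$$
Thus $\|V_{i,l}\|_S\le C+C\epsilon\max_{j<l}\|V_{i,j}\|_S$. By induction,
$$\|V_{i,l}\|_S\lesssim1,\qquad\|P_aV_{i,l}\|_S\lesssim c_a.$$

**Step 3: $(\Box U)q_k\psi\equiv0$.** We first show that for $i\le k_*$ and $h$ of frequency comparable to $2^k$,
$$\|h\,P_i\Box F(\psi)\|_N\lesssim\epsilon^22^{-\delta(k-i)/4}\|h\|_S.\tag{3.11}$$
By the equation, $\Box F(\psi)$ is a finite sum of terms $\tilde F(\psi)Q(f,g)$. Consider the pieces $Q(f_b,g_l)$ with $b\le l$, and let $n=\lfloor(i+k)/2\rfloor$.

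If $l\le n$, only $\tilde F_{<n+10}$ contributes. Discard $P_i$ and absorb this factor into $h$. Then (3.4) gives the bound $\sum_{b\le l\le n}2^{-\delta(k-b)}c_bc_l\|h\|_S$, which suffices.

If $l>n$, split $\tilde F=\tilde F_{<i-10}+\sum_{a\ge i-10}\tilde F_a$. The first part forces $b=l+O(1)$, and we use (3.2) and (3.3). For the second we use (3.4). Together they give
$$\sum_{b\le l}\|P_i(\tilde FQ(f_b,g_l))\|_N\lesssim\epsilon^2(l-i)^22^{-\delta(l-i)}.$$
Summing over $l>n$ and multiplying by $h$ with (3.2) proves (3.11).

Now expand
$$\Box U=\sum_{j_0<j\le k_*}\big(2Q(V_{j_0,j-1},B_j)+V_{j_0,j-1}\Box B_j\big)V_{j,k_*},$$
$$\Box B_j=(\Box A_{r,<j-10})\psi^r_j+2Q(A_{r,<j-10},\psi^r_j)+A_{r,<j-10}\Box\psi^r_j.$$
Working entry by entry, absorb all undifferentiated factors into $q_k\psi$ by (3.2). Apply (3.4) to the null forms and (3.11) to the other terms. The $j$th summand of $(\Box U)q_k\psi$ is then $O(\epsilon^22^{-\delta(k-j)/4}c_k)$ in $N$, which is summable.

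**Step 4: cancellation.** By (3.9) and Step 3,
$$\Box(Uq_k\psi)\equiv2\sum_{j_0<j\le k_*}\Big(\psi^r_j\,Q(V_{j_0,j-1}A_{r,<j-10},q_k\psi)-(U-V_{j_0,j-1})A_{r,<j-10}Q(\psi^r_j,q_k\psi)\Big).$$
By the product rule, (3.2) and (3.4), the first summand has $N$ norm at most
$$C\sum_{a\le j+O(1)}2^{-\delta(j-a)}c_ac_jc_k\lesssim c_j^2c_k.$$
By (3.10), $\sum_a2^{-\delta(a-j)_+}\|P_a(U-V_{j_0,j-1})\|_S\lesssim c_j$, so the second summand has the same bound. Hence $\Box(Uq_k\psi)\equiv0$.

By (3.1), $Uq_k\psi$ stays within $O(\epsilon c_k)$ of a free wave in the energy norm. Also
$$\|(\partial U)q_k\psi\|_2\le\|\partial U\|_2\|q_k\psi\|_\infty\lesssim\epsilon c_k.$$
The energy pairing of two free waves is constant, so Cauchy–Schwarz in $k$ gives (b).

**Step 5: scattering.** By (3.9), $\|\Box q_k\psi\|_N\lesssim c_k(\epsilon+\sum_jc_j)$ on every interval. Let $w_{k,t}$ be the free wave with the same data as $q_k\psi$ at time $t$. By (3.1) and (3.5),
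$$\sum_i\|\partial(w_{k,t_{i+1}}-w_{k,t_i})\|_2^2<\infty$$
for every increasing sequence $t_i$. Thus $w_{k,t}$ converges in the energy norm as $t\to\infty$. Since $\|\partial w_{k,t}\|_2\lesssim c_k$, we may apply $q_k$ and sum over $k$. This proves (c). ∎

## 4. Outgoing free waves

The next lemma is a Hilbert-valued variant of the linear channel estimates of [DJKM1, DJKM2]. We prove it with Klainerman's vector fields.

**Lemma 4.1.** *Let $z_n$ be free waves of bounded energy with values in a Hilbert space. Suppose their data at $t=1$ are supported in $\{||x|-1|\le\sigma_n,\ \hat x\in J_0\}$, where $\sigma_n\to0$ and $J_0\subset S^1$ is compact. Suppose also that*
$$\|z_n(1)\|_2+\|\bar\partial z_n(1)\|_2\to0.$$
*Then for every $\eta>0$ and every neighbourhood $J_1$ of $J_0$, the energy of $z_n(t)$ outside $\{||x|-t|<\eta,\ \hat x\in J_1\}$ tends to zero, uniformly in $t\ge1$.*

*Proof.* We drop the index $n$. The supports have vanishing measure, so $z(1)$ and $\partial z(1)$ tend to zero in $L^1\cap L^{3/2}$. Their parts of frequency $O(1)$ therefore tend to zero in $L^2(\langle x\rangle^2dx)$, and we remove these parts. Since $\partial_tz(1)\to0$ in $H^{-1}$, we then have $\sup_t\|z(t)\|_2=o(1)$.

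Put
$$Z_0=t\partial_t+x\cdot\nabla+1,\qquad Z_i=t\partial_i+x_i\partial_t,\qquad Z_{il}=x_i\partial_l-x_l\partial_i.$$
By hypothesis, $Z_0z$, $Z_iz$ and $Z_{il}z$ are $o(1)$ in $L^2$ at $t=1$. They are free waves, and direct calculation gives
$$\partial_tZ_0z=\partial_iZ_iz,\qquad\partial_tZ_iz=\partial_iZ_0z+\partial_lZ_{il}z.$$
Conservation of the $L^2\times\dot H^{-1}$ norm shows that $Z_0z$ and $Z_iz$ are $o(1)$ in $L^\infty_tL^2_x$. Now use
$$(t^2-|x|^2)\partial_tz=t(Z_0-1)z-x_iZ_iz,\qquad t\,\bar\partial_iz=Z_iz+(t-|x|)\hat x_i\partial_tz.$$
These identities give
$$\sup_{t\ge1}\big(\|(t-|x|)\partial_tz\|_2+t\|\bar\partial z\|_2\big)=o(1),\tag{4.1}$$
which proves the radial localization.

For the angular localization, take $a\in C_c^\infty(\mathbb R^2\setminus0)$ with $0\le a\le1$, equal to $1$ near $J_0$ and supported in the sector over $J_1$. By (4.1),
$$\frac d{dt}\int a(x/t)\,e\,dx=\frac1t\int\nabla a(x/t)\cdot\Big(p-\frac xt\,e\Big)dx=o(1)\,t^{-2}.$$
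Integration in $t$ finishes the proof. ∎

## 5. Proof of Theorem A

We work with two classes of maps and scales.

* **(B)** $\phi$ is smooth near a truncated cone $\{|x|\le t,\ 0<t\le t_0\}$, and $\lambda_n\to0$. We extend $\phi$ by Lemma 2.2.
* **(G)** $\phi$ is classical for large $t$ and constant for $|x|\ge t-c$ with some $c>0$, and $\lambda_n\to\infty$.

Inside the cone, a Lorentz boost changes $t$ and $t-|x|$ by bounded factors. Both classes are therefore preserved by boosting the map in the cone and extending it again.

### 5.1. Limit measures

Let $\phi_n(t,x)=\phi(\lambda_nt,\lambda_nx)$. The conservation laws make $e[\phi_n]$ and $p[\phi_n]$ equicontinuous in $t$ as distributions in $x$. Along a subsequence they converge vaguely, for every $t>0$, to measures $\mu_t$ and $\pi_t$. These are supported in $|x|\le t$. In case (B) this follows from (2.2), which also shows that they do not depend on the extension.

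Let $F\subset S^1$ be closed and $0<t<1$. The closed $(1-t)$-neighbourhood of $F$ meets $\{|x|\le t\}$ exactly in $tF$. Finite speed of propagation therefore gives
$$\mu_1(F)\le\mu_t(tF).\tag{5.1}$$

Integrating (2.1) in $c$ gives
$$\int_{t_1}^{t_2}\!\!\int_{||x|-t|<\sigma}|\bar\partial\phi_n|^2\,dx\,dt\lesssim\sigma.\tag{5.2}$$
Hence, for almost every $t$, the nonnegative measure $\mu_t-\hat x\cdot\pi_t$ gives no mass to $|x|=t$. We call such $t$ *good*. Multiplying $\lambda_n$ by a constant moves any good time to $t=1$. If $t=1$ is good, then
$$\|\bar\partial\phi_n(1)\|_{L^2(||x|-1|<\sigma_n)}\to0\quad\text{whenever }\sigma_n\to0.\tag{5.3}$$

### 5.2. Arcs of small mass

**Proposition 5.1.** *There are $\epsilon_1,C>0$, depending only on $M$, with the following property. Suppose $t=1$ is good, and let $J\subsetneq S^1$ be a closed arc with interior $J^\circ$ and $\mu_1(J)<\epsilon_1^2$.*

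*In case (B), $\mu_1(J^\circ)\le C\mu_1(J)^{3/2}$.*

*In case (G), there is $G\in L^2(\mathbb R\times J^\circ)$ such that, for all $A>0$ and all compact $J'\subset J^\circ$,*
$$\|\partial\phi(t)-\mathcal R_G(t)\|_{L^2(|x|>t-A,\ \hat x\in J')}\to0\quad\text{as }t\to\infty.\tag{5.4}$$
*Moreover, $\mu_1(J^\circ)\le\|G\|^2_{L^2(\mathbb R\times J^\circ)}+C\mu_1(J)^{3/2}$.*

*Proof.* Fix $\epsilon$ with $\mu_1(J)<\epsilon^2<\epsilon_1^2$. Fix closed arcs $J''\subset(J')^\circ$ and $J'\subset J^\circ$. In case (B), use an extension with $\kappa<\epsilon^2-\mu_1(J)$.

**Step 1: a small solution.** Choose a smooth function $b$ on $S^1$, positive on $J^\circ$ and negative off $J$. Let
$$K=\{r\theta:0\le r\le1-\eta_0b(\theta)\}.$$
As $\eta_0\to0$, the set $\overline{K^c}\cap\{|x|\le1\}$ decreases to $J$. For small fixed $\eta_0$ and large $n$, the energy of $\phi_n(1)$ outside $K$ is therefore less than $\epsilon^2$. Lemma 2.1 gives global classical wave maps $\psi_n$, of energy $O(\epsilon^2)$, with the same data as $\phi_n$ outside $K$ at $t=1$.

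If $\eta_0$ is small, there is $\eta\in(0,\frac12)$ such that $\theta\cdot x'\le1-\eta$ for all $\theta\in J'$ and $x'\in K$. Indeed, if $\hat x'$ is near $J'$, then $|x'|\le1-c\eta_0$. Otherwise $\theta\cdot x'\le(1-c)(1+C\eta_0)$.

It follows that $\operatorname{dist}(x,K)\ge|x|-1+\eta$ when $\hat x\in J'$. By finite speed of propagation,
$$\psi_n=\phi_n\quad\text{on }\{t\ge1,\ |x|>t-\eta,\ \hat x\in J'\},\tag{5.5}$$
for as long as $\phi_n$ is defined.

We will prove that, for any times $\tau_n\ge1$,
$$\mu_1(J'')\le\limsup_n\int_{||x|-\tau_n|<\eta,\ \hat x\in J'}e[\psi_n](\tau_n)\,dx+C\epsilon^3.\tag{5.6}$$
The constant $C$ will not depend on $\eta$ or on the arcs.

**Step 2: cutoffs.** Let $\zeta_\sigma(x)=\chi(\hat x)\beta((|x|-1)/\sigma)$, where $\chi,\beta$ are smooth and take values in $[0,1]$. We take $\chi=1$ on $J''$, $\operatorname{supp}\chi\subset(J')^\circ$, $\beta(0)=1$ and $\operatorname{supp}\beta\subset(-1,1)$. Let $k(\sigma)=\lceil2\log_2(1/\sigma)\rceil$.

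Pass to a subsequence with $\partial\psi_n(1)\rightharpoonup V$ in $L^2$. For fixed $\sigma$, the operator $f\mapsto(q_k(\zeta_\sigma f))_{k<k(\sigma)}$ is compact. Also $\|\zeta_\sigma V\|_2\to0$ as $\sigma\to0$. We can therefore let $\sigma_n\to0$ so slowly that, with $\zeta=\zeta_{\sigma_n}$ and $k_n=k(\sigma_n)$,
$$\sum_{k<k_n}\|q_k(\zeta\partial\psi_n(1))\|_2^2\to0,\qquad a_n:=\int\zeta|\partial\psi_n(1)|^2\ge2\mu_1(J'')-o(1).\tag{5.7}$$
We will also use the elementary commutator bound
$$\sum_{k\ge k_n}\|[q_k,h]f\|_2^2\lesssim4^{-k_n}\|\nabla h\|_\infty^2\|f\|_2^2.\tag{5.8}$$
Note that $2^{-k_n}\|\nabla\zeta\|_\infty\to0$.

**Step 3: the gauge varies slowly on the shell.** Write $\psi=\psi_n$, and let $U_k$ be given by Proposition 3.1. We claim that, at $t=1$,
$$\sup_{j\ge k_n/2}\ \sup_{\operatorname{supp}\zeta}\big(|P_j\psi|+2^{-j}|\nabla P_j\psi|\big)\to0.$$
Take any $j_n\ge k_n/2$ and $x_n\in\operatorname{supp}\zeta$, with $x_n\to\theta\in S^1$. Along a subsequence, the bounded maps $\psi(1,x_n+2^{-j_n}\,\cdot)$ converge weakly in $H^1_{loc}$ and almost everywhere. The limit has finite Dirichlet energy. By (5.3), its derivative in the direction $\theta^\perp$ vanishes. Hence it is constant, and the claim follows.

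The frequencies $j<k_n/2$ contribute $O(2^{k_n/2})$ to the bound in Proposition 3.1(a). Therefore
$$\sup_{k\ge k_n}2^{-k}\|\nabla(\zeta U_k(1))\|_\infty\to0.\tag{5.9}$$

**Step 4: a test wave.** Let $z=(z_k)_{k\ge k_n}$ be the $\ell^2$-valued free wave with
$$(z_k,\partial_tz_k)=(\zeta U_kq_k\psi,\ \zeta U_kq_k\partial_t\psi)\quad\text{at }t=1.$$
Then $\|z(1)\|_2\lesssim2^{-k_n}$. By (5.8) and (5.9), at $t=1$ and in $\ell^2L^2$,
$$\partial z_k=U_kq_k(\zeta\partial\psi)+o(1),\qquad\bar\partial z_k=U_kq_k(\zeta\bar\partial\psi)+o(1).$$
The last expression is $o(1)$ by (5.3). Thus Lemma 4.1 applies to $z$.

Let $\mathcal P(t)=\sum_{k\ge k_n}\langle U_kq_k\partial\psi(t),\partial z_k(t)\rangle$. Proposition 3.1(a), (5.7) and $\zeta^2\le\zeta$ give
$$\mathcal P(1)=a_n+O(\epsilon^4)+o(1),\qquad\|\partial z\|_2^2\le a_n+C\epsilon^4+o(1).$$
Proposition 3.1(b) gives $|\mathcal P(\tau_n)-\mathcal P(1)|\le C\epsilon^3+o(1)$.

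By Lemma 4.1 there are uniformly Lipschitz cutoffs $0\le\xi_n\le1$, supported in the region of integration in (5.6), with $\|(1-\xi_n)\partial z(\tau_n)\|_2\to0$. Using Cauchy–Schwarz, Proposition 3.1(a) and (5.8), we obtain
$$\mathcal P(\tau_n)\le\tfrac12\|\xi_n\partial\psi(\tau_n)\|_2^2+\tfrac12\|\partial z\|_2^2+C\epsilon^4+o(1).$$
These estimates combine to give $a_n/2\le\int\xi_n^2\,e[\psi](\tau_n)+C\epsilon^3+o(1)$. With (5.7), this proves (5.6).

**Step 5: the choice of $\tau_n$.** In case (B), take $\tau_n=\tau/\lambda_n$, with $\tau$ from Lemma 2.2. By (5.5), the integral in (5.6) is at most the energy of $\phi(\tau)$ in an annulus of width $2\eta\lambda_n$. It tends to zero.

In case (G), given $A$, fix $n$ with $\eta\lambda_n>A$. By (5.5) and Proposition 3.1(c), (5.4) holds for some $G$ defined on $(-A,\infty)\times J'$. These functions are uniquely determined by $\phi$, and their squared norms are bounded by the energy. They therefore define one $G\in L^2(\mathbb R\times J^\circ)$. For each $n$, choose $\tau_n$ so large that the integral in (5.6) is at most $\|G\|^2_{L^2(\mathbb R\times J^\circ)}+1/n$.

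In both cases, let $J''$ increase to $J^\circ$ and let $\epsilon^2$ decrease to $\mu_1(J)$. ∎

### 5.3. Point masses

**Lemma 5.2.** *The measure $\mu_1$ has no atom on $S^1$.*

*Proof.* Suppose $\mu_1(\{\omega\})>0$ with $|\omega|=1$. By (5.1), $m(t)=\mu_t(\{t\omega\})$ satisfies $0<m(t)\le E$ for $t<1$.

Let $\Lambda$ be the boost along $\omega$ with $\Lambda(1,\omega)=D(1,\omega)$, where $D>0$ will be small. Put $\phi^\Lambda=\phi\circ\Lambda^{-1}$. Along a further subsequence, define $\mu_t^\Lambda$ and $m^\Lambda$ using the same scales $\lambda_n$.

Near the ray $\{t(1,\omega)\}$ we have
$$\partial\phi_n=(1,-\omega)\partial_t\phi_n+O\big(|\bar\partial\phi_n|+|\hat x-\omega||\partial\phi_n|\big).$$
The boost multiplies the covector $(1,-\omega)$ by $D$. Hence, inside the cone,
$$\big|e[\phi_n^\Lambda]\circ\Lambda-D^2e[\phi_n]\big|\lesssim_\Lambda|\partial\phi_n|\big(|\bar\partial\phi_n|+|\hat x-\omega||\partial\phi_n|\big).$$
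By (5.2), the right side has integral $O(\sigma^{1/2})$ over the $\sigma$-neighbourhood of any compact segment of the ray. Let $n\to\infty$ and then $\sigma\to0$. The boost preserves spacetime volume and acts on the ray by $t\mapsto Dt$. We conclude that
$$m^\Lambda(Dt)=D\,m(t)\quad\text{for almost every }t.$$

Choose such a $t<1$ for which $Dt$ is good for $\phi^\Lambda$, and rescale that time to $1$. This gives an atom on $S^1$ of mass $m'\in(0,DE]$. If $DE<\epsilon_1^2$, Proposition 5.1 applies to arcs shrinking to $\omega$ and yields $m'\le C(m')^{3/2}$. This is impossible when $C(DE)^{1/2}<1$. ∎

### 5.4. Conclusion

Suppose $t=1$ is good. By Lemma 5.2, every point of $S^1$ lies in the interior of an arc of small mass. In case (G), (5.4) therefore defines $G$ on all of $\mathbb R\times S^1$, independently of the sequence $\lambda_n$. The free wave $w$ with radiation field $G$ satisfies
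$$\|\partial(\phi-w)(t)\|_{L^2(|x|>t-A)}\to0\quad\text{for every }A.\tag{5.10}$$
In case (B), put $G=0$.

Partition $S^1$ into arcs of mass at most $\alpha$. Summing Proposition 5.1 gives
$$\mu_1(S^1)\le\|G\|_2^2+C\alpha^{1/2}E.$$
Letting $\alpha\to0$, we obtain
$$\mu_1(S^1)\le\|G\|_2^2.\tag{5.11}$$
By (5.1), applied with a good $t<1$, this also holds when $t=1$ is not good. The sequence $\lambda_n$ was arbitrary, so part (i) follows.

For (ii), take any $\lambda_n\to\infty$ and $\delta_n\to0$. We may enlarge $\delta_n$ so that $\delta_n\lambda_n\to\infty$. By (5.11), the energy of $\phi(\lambda_n)$ in $|x|>(1-\delta_n)\lambda_n$ is at most $\|G\|_2^2+o(1)$. By (5.10), its energy in $|x|>\lambda_n-A$ tends to $\|G\|^2_{L^2((-A,\infty)\times S^1)}$.

In the region between these radii, both $\phi$ and $w$ therefore have energy at most $\|G\|^2_{L^2((-\infty,-A)\times S^1)}+o(1)$. Use (5.10) once more and let $A\to\infty$. This proves Theorem A. ∎

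## 6. The interior of the cone

From now on $M$ is homogeneous. In the blow-up case we place the singular point under consideration at the origin. On the unit disc $\mathbb D$, set
$$u(s,y)=\phi(e^s,e^sy),\qquad g=I-y\otimes y.$$
Then $\|u_s\|_2+\|\nabla u\|_2$ is bounded, and
$$u_{ss}-2y\cdot\nabla u_s-u_s-\operatorname{div}(g\nabla u)-y\cdot\nabla u\ \perp\ T_uM.\tag{6.1}$$
Constants may now depend on the energy.

### 6.1. Two vanishing conditions

The first is the Morawetz estimate, which goes back to Grillakis and Tao; see [J, ST2].

**Lemma 6.1.** *On any $s$-interval $I$ of length $L\ge1$, $\int_I\|u_s\|_{L^2(\mathbb D)}^2\,ds\lesssim L^{1/2}$.*

*Proof.* Let $\rho=(1+\epsilon-|y|^2)^{-1/2}$ and $\mathcal E=\frac12\int_{\mathbb D}\rho\,(|u_s|^2+g\nabla u\cdot\nabla u)$. Multiplying (6.1) by $\rho u_s$ gives
$$\mathcal E'+(1+\epsilon)\int_{\mathbb D}\rho^3|u_s|^2=\epsilon\int_{\mathbb D}\rho^3u_s\cdot(y\cdot\nabla u)+\epsilon^{-1/2}\int_{\partial\mathbb D}|u_s|^2.$$
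We have $\mathcal E\lesssim\epsilon^{-1/2}$. By (2.1), the last term has time integral $O(\epsilon^{-1/2})$. The first term on the right is at most $\frac12\int\rho^3|u_s|^2+C\epsilon^{1/2}$. Take $\epsilon=1/L$. ∎

For a Killing field $X$ of $M$, define
$$j_X=X(u)\cdot u_s,\qquad\mathbf J_X=X(u)\cdot\nabla u,\qquad\mathcal D_X=\operatorname{div}(g\mathbf J_X)+y\cdot\mathbf J_X.$$
Noether's law $\partial^\alpha(X(\phi)\cdot\partial_\alpha\phi)=0$ becomes
$$\mathcal D_X=\partial_s(j_X-y\cdot\mathbf J_X)-(y\cdot\nabla+1)j_X.\tag{6.2}$$

**Lemma 6.2.** *For $\vartheta\in C_c^\infty(\mathbb D)$, we have $\int_I\|\vartheta\mathcal D_X\|_{H^{-1}}^2\,ds=o(L)$ as $L=|I|\to\infty$.*

*Proof.* Let $\chi(s)$ be a cutoff with bounded derivative, equal to $1$ on $I$ except within distance $2$ of its ends. We take it to vanish outside $I$ and within distance $1$ of the ends. Let $\Pi$ be the Fourier projection in $(s,y)$ onto $|\sigma|>\gamma\langle\xi\rangle$, where $(\sigma,\xi)$ are the dual variables. By (6.2) and Lemma 6.1,
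$$\|(1-\Pi)(\chi\vartheta\mathcal D_X)\|^2_{L^2H^{-1}}\lesssim\gamma^2L+L^{1/2}.$$

For the other part we use the definition of $\mathcal D_X$. It expresses $\chi\vartheta\mathcal D_X$ as a finite sum of components of products $v\nabla v'$ and of their first spatial derivatives. Here $v$ and $v'$ are components of $X(u)$ and $u$, multiplied by smooth cutoffs supported in $I\times\mathbb D$. They are bounded in $L^\infty\cap L^\infty_sH^1_y$, and
$$\|\partial_sv\|^2_{L^2_{s,y}}+\|\partial_sv'\|^2_{L^2_{s,y}}\lesssim L^{1/2}.$$

Use inhomogeneous Littlewood–Paley projections in $y$. For $m\ge10$ write
$$P_k(v\nabla v')=T_k+R_k,\qquad T_k=P_k\big(v_{\le k+m+5}\nabla v'_{[k-m,k+m]}\big).$$
At each $s$, Bernstein's inequality gives
$$\|R_k\|_2\lesssim2^{k-m}\|v_{[k-3,k+3]}\|_2+\sum_{l>k+m}2^{k-l}\|\nabla v'_l\|_2,$$
$$2^{-k}\|\partial_sT_k\|_2\lesssim_m\|\partial_sv\|_2\|\nabla v'_{[k-m,k+m]}\|_2+\|\partial_sv'_{[k-m,k+m]}\|_2.$$
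Also $\|\Pi T_k\|_{L^2_{s,y}}\lesssim\gamma^{-1}2^{-k}\|\partial_sT_k\|_{L^2_{s,y}}$. Square summation in $k$ yields
$$\|\Pi(v\nabla v')\|^2_{L^2_{s,y}}\lesssim4^{-m}L+C(m,\gamma)L^{1/2}.$$
Divide by $L$ and let $L\to\infty$. Then let $m\to\infty$ and $\gamma\to0$. ∎

Fix a basis of Killing fields, and cutoffs $\vartheta_i$ equal to $1$ on discs exhausting $\mathbb D$. The bounded function
$$\|u_s\|_2^2+\sum_i2^{-i}\min\Big(1,\sum_X\|\vartheta_i\mathcal D_X\|^2_{H^{-1}}\Big)$$
has mean tending to zero over long intervals. So does its sum over the singular points. By the Koopman–von Neumann lemma, this sum tends to zero along a set of $s$ of density one. Let $\mathcal T$ be the corresponding set of times $t=e^s$. Along $\mathcal T$,
$$u_s\to0\ \text{ in }L^2(\mathbb D),\qquad\mathcal D_X\to0\ \text{ in }H^{-1}_{loc}(\mathbb D)\ \text{ for all }X.\tag{6.3}$$

### 6.2. Decomposition at a fixed time

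The remaining step is elliptic. It combines Hélein's use of Killing fields [H] with a bubbling argument of Brezis–Coron type [BC]. We use three known facts.

1. Weakly harmonic maps from surfaces into $M$ are smooth [H].
2. Finite-energy harmonic maps $\mathbb R^2\to M$ extend smoothly to $S^2$ and are weakly conformal. The nonconstant ones have energy at least $c(M)>0$ [SU].
3. A smooth finite-energy wave map in the open cone which depends only on $x/t$ is constant [ST2, §4].

**Proposition 6.3.** *Let $u_n:\mathbb D\to M$ be bounded in $H^1$, with $\mathcal D_X[u_n]\to0$ in $H^{-1}_{loc}$ for all $X$. Along a subsequence,*
$$\nabla u_n-\sum_{j=1}^m\nabla\Big[h_j\Big(\frac{y-y_n^j}{\rho_n^j}\Big)\Big]\to0\quad\text{in }L^2_{loc}(\mathbb D).$$
*Here $h_j=H^j_{\ell_j}(0,\cdot)$, $y_n^j\to\ell_j\in\mathbb D$ and $\rho_n^j\to0$. The frames $(y_n^j,\rho^j_n)$ are pairwise orthogonal in the sense of Theorem B.*

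*Proof.* The Killing fields span every tangent space. Inverting $\sum_XX\otimes X$ gives smooth vector fields $Y_X$ with $v=\sum_XY_X\,(X\cdot v)$ for all $v\in TM$. Every tangential variation is thus a combination of Killing fields. It follows that an $H^1$ map satisfying all the Noether conservation laws is weakly harmonic.

Put $\mathbf A=(1-|y|^2)^{-1/2}g$, so that $\operatorname{div}(\mathbf A\mathbf J_X)=(1-|y|^2)^{-1/2}\mathcal D_X$.

**Weak limits.** The currents pass to weak $H^1$ limits. Hence a weak limit $u_\infty$ of $u_n$ is harmonic for the metric $\mathbf A^{-1}$. By fact 1, $u_\infty(x/t)$ is a smooth wave map. By fact 3, $u_\infty$ is constant.

Suppose $y_n\to\ell\in\mathbb D$ and $\rho_n\to0$. Rescaled test functions are bounded in $H^1$. Hence every weak limit of $u_n(y_n+\rho_n\,\cdot)$ satisfies $\operatorname{div}((I-\ell\otimes\ell)\mathbf J_X)=0$ for all $X$. Such a limit is constant or equals some $H_\ell(0,\cdot)$. By conformality, the Dirichlet energy of $H_\ell(0,\cdot)$ is at least that of $H$.

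Passing to subsequences, select pairwise orthogonal frames with nonconstant limits $h_j$ for as long as this is possible. By Bessel's inequality and fact 2, the process stops. Define
$$r_n=u_n-u_\infty-\sum_j\Big(h_j\Big(\frac{y-y^j_n}{\rho_n^j}\Big)-h_j(\infty)\Big).$$
This sequence is bounded in $L^\infty\cap H^1$ and tends to zero in $L^2$. Its gradient tends weakly to zero in each selected frame.

**The remainder has no concentration.** Fix $0\le\vartheta\in C_c^\infty(\mathbb D)$. We claim
$$\sup_k\|P_k(\vartheta r_n)\|_\infty\to0.\tag{6.4}$$
Otherwise $|P_{k_n}(\vartheta r_n)(y_n)|\ge c>0$ along a subsequence. Then $k_n\to\infty$, and we may assume that $y_n$ converges to a point of $\operatorname{supp}\vartheta$. So $r_n$ has a nonconstant weak limit in the frame $(y_n,2^{-k_n})$. This frame must be orthogonal to the selected ones. Then $u_n$ also has a nonconstant limit in it, which contradicts maximality.

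**A trilinear estimate.** For $a,b,c\in H^1(\mathbb R^2)$ with $a$ bounded,
$$\Big|\int a\,\nabla^\perp b\cdot\nabla c\Big|\lesssim\|\nabla a\|_2\|\nabla b\|_2\|\nabla c\|_2^{2/3}\sup_k\|c_k\|_\infty^{1/3}.\tag{6.5}$$
To see this, decompose into frequencies $k_1\le k_2\le k_3=k_2+O(1)$. The form is alternating, so we may place the derivatives on the two lower frequencies. Each term is then bounded by $2^{(k_1-k_3)/3}$ times the product of the three quantities $2^{2k_i/3}\|f_{k_i}\|_3$, where $f$ runs over $a,b,c$. Now use Hölder's inequality in $k$, together with
$$\sum_k2^{2k}\|f_k\|_3^3\lesssim\|\nabla f\|_2^2\sup_k\|f_k\|_\infty\lesssim\|\nabla f\|_2^3.$$

**Strong convergence.** Take a disc $\mathbb D'\Subset\mathbb D$ containing $\operatorname{supp}\vartheta$. The Hodge decomposition gives $\mathbf A\mathbf J_X[u_n]=\nabla^\perp b_{X,n}+o_{L^2}(1)$ on $\mathbb D'$, with $b_{X,n}$ bounded in $H^1$. After inserting cutoffs, (6.4) and (6.5) imply
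$$\int\mathbf A\nabla u_n\cdot\nabla(\vartheta r_n)=\sum_X\int Y_X(u_n)\cdot\big(\nabla^\perp b_{X,n}\cdot\nabla(\vartheta r_n)\big)+o(1)\to0.$$
Since $r_n\to0$ in $L^2$ and $\nabla r_n\rightharpoonup0$ in each selected frame, the left side equals $\int\vartheta\,\mathbf A\nabla r_n\cdot\nabla r_n+o(1)$. Hence $\nabla r_n\to0$ in $L^2_{loc}$. ∎

### 6.3. Proof of Theorem B

Let $t_n\in\mathcal T$. Apply Proposition 6.3 to $u(\log t_n)$ in each cone, and put
$$\lambda_n^j=t_n\rho_n^j,\qquad x_n^j=z_j+t_ny_n^j.$$
We have $t\partial_t\phi=u_s-y\cdot\nabla u$ and $\partial_tH_\ell=-\ell\cdot\nabla H_\ell$. So (6.3) gives the corresponding expansion of $\partial_t\phi$.

The term $R_n$ has vanishing energy on $|x-z_j|\le(1-\delta)t_n$. Thus (1.2) holds on these discs for every $\delta>0$.

For small $\delta$, the solitons have vanishing energy outside these discs. There, Theorem A and (1.1) show that $\partial\phi(t_n)-R_n$ tends to zero in $L^2$ as $n\to\infty$ and then $\delta\to0$. This proves (1.2). Each $z\in\Sigma$ carries a soliton because $E_z>0$. ∎

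## 7. Proof of Corollary C

Harmonic maps $S^2\to S^2$ are holomorphic or antiholomorphic, and have energy $4\pi|\deg|$. Boosts increase their energy. Hence $E_z<8\pi$ forces exactly one soliton at $z$.

In general we may assume that $z=0$, $\ell=(v,0)$, and the degrees are positive. With $\beta=\sqrt{1-v^2}$, the boosted Bogomolny identity is
$$e-\ell\cdot p-\beta\,\phi\cdot(\partial_1\phi\times\partial_2\phi)=\tfrac12|\partial_t\phi+v\partial_1\phi|^2+\tfrac12|\partial_2\phi-\beta\,\phi\times\partial_1\phi|^2.$$
Each density on the left is conserved, and its flux through $|x|=t$ is bounded by $C|\bar\partial\phi|^2$. By (2.1), the integral of the right side over $|x|<t$ therefore has a limit as $t\to0$.

Both squares vanish on each soliton of the given decomposition. Along that sequence, $\phi$ converges locally in measure to each soliton in its own frame. So (1.2) shows that the limit is zero.

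It follows that $p-\ell e\to0$ in $L^1(|x|<t)$. The limit measures of §5.1 then satisfy $\partial_t\mu+\ell\cdot\nabla\mu=0$. They are supported in $|x|\le t$ for all $t>0$, so $\mu_t=E_z\delta_{t\ell}$. Hence, as $s\to-\infty$ without restriction,
$$\|\,|y-\ell|\,\nabla u\|_2\to0,\qquad\|u_s\|_2\to0.$$

The Noether currents are the components of $\mathbf J=u\times\nabla u$. The vanishing of the second square gives
$$g\mathbf J=\beta(\partial_2u,-\partial_1u)+o_{L^2}(1),$$
and the main term is divergence free. Also $y\cdot\mathbf J\rightharpoonup0$ in $L^2$, so it tends to zero in $H^{-1}$. Thus (6.3) holds along every sequence, and the argument of §6.3 applies. All velocities equal $\ell$ because $\mu_1=E_z\delta_\ell$. ∎

## References

[BC] H. Brezis, J.-M. Coron, *Convergence of solutions of H-systems or how to blow bubbles*, Arch. Rational Mech. Anal. 89 (1985).

[C] R. Côte, *On the soliton resolution for equivariant wave maps to the sphere*, Comm. Pure Appl. Math. 68 (2015).

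[CL] R. Côte, C. Laurent, *Concentration close to the cone for linear waves*, Rev. Mat. Iberoam. 40 (2024).

[DJKM1] T. Duyckaerts, H. Jia, C. Kenig, F. Merle, *Soliton resolution along a sequence of times for the focusing energy critical wave equation*, Geom. Funct. Anal. 27 (2017).

[DJKM2] T. Duyckaerts, H. Jia, C. Kenig, F. Merle, *Universality of blow up profile for small blow up solutions to the energy critical wave map equation*, Int. Math. Res. Not. (2018); arXiv:1612.04927.

[DKMM] T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, *Soliton resolution for critical co-rotational wave maps and radial cubic wave equation*, Comm. Math. Phys. 391 (2022).

[F] F. G. Friedlander, *Radiation fields and hyperbolic scattering theory*, Math. Proc. Cambridge Philos. Soc. 88 (1980).

[Gr] R. Grinis, *Quantization of time-like energy for wave maps into spheres*, Comm. Math. Phys. 352 (2017); arXiv:1601.07452.

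[H] F. Hélein, *Regularity of weakly harmonic maps from a surface into a manifold with symmetries*, Manuscripta Math. 70 (1991).

[J] H. Jia, *Soliton resolution along a sequence of times with dispersive error for type II singular solutions to focusing energy critical wave equation*, arXiv preprint (October 2015).

[JK] H. Jia, C. Kenig, *Asymptotic decomposition for semilinear wave and equivariant wave map equations*, Amer. J. Math. 139 (2017); arXiv:1503.06715.

[JL] J. Jendrej, A. Lawrie, *Soliton resolution for energy-critical wave maps in the equivariant case*, arXiv:2106.10738.

[SU] J. Sacks, K. Uhlenbeck, *The existence of minimal immersions of 2-spheres*, Ann. of Math. 113 (1981).

[ST1] J. Sterbenz, D. Tataru, *Energy dispersed large data wave maps in 2+1 dimensions*, Comm. Math. Phys. 298 (2010); arXiv:0906.3384.

[ST2] J. Sterbenz, D. Tataru, *Regularity of wave-maps in dimension 2+1*, Comm. Math. Phys. 298 (2010); arXiv:0907.3148.

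[T1] T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001).

[Ta] D. Tataru, *Rough solutions for the wave maps equation*, Amer. J. Math. 127 (2005).
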